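\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbf{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\NB}{\mathcal{N}}
\newcommand{\eps}{\epsilon}
\newcommand{\nlr}{\nleftrightarrow}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[How much expansion makes $p_c$ local?]{How much expansion makes the critical percolation probability local?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Benjamini, Nachmias and Peres proved that the critical probability of a non-amenable $d$-regular graph of girth $g$ is within $O(1/g)$ of $1/(d-1)$. We make the error exponentially small in $g$, and we replace non-amenability by an isoperimetric inequality of any dimension greater than one. We also prove that $p_c$ is local, for an arbitrary transitive limit, along sequences of graphs with no symmetry and only polylogarithmic isoperimetry. This extends the locality theorem of Easo and Hutchcroft.
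\end{abstract}

\maketitle

\section{Introduction}
For an infinite graph $G$, let $\prob_p$ be the law of Bernoulli bond percolation with parameter $p$, let $\C(x)$ be the open cluster of a vertex $x$, and let
$$ p_c(G)=\sup\big\{p\in[0,1] \,:\, \prob_p(|\C(x)|=\infty)=0\big\}\,. $$
Our infinite graphs are always simple, connected and locally finite. Suppose we know what $G$ looks like near each of its vertices. How much must we know about its large scale geometry in order to locate $p_c$, and how accurately can we locate it? We show that a very weak isoperimetric inequality is enough, and that for locally tree-like graphs the error is exponentially small.

Let $G$ be $d$-regular with $d\geq3$. Write $g$ for its girth, the length of its shortest cycle, which we assume is finite. Write $\lambda_1$ for the infimum of the $\ell^2$ spectrum of $I-P$, where $P$ is the transition operator of simple random walk. Thus $\lambda_1>0$ exactly when $G$ is non-amenable. Counting paths gives $p_c(G)\geq 1/(d-1)$, and the main theorem of Benjamini, Nachmias and Peres \cite{BNP} is the upper bound
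\begin{equation}\label{bnp}
p_c(G)\leq \frac1{d-1}+\frac{C\log(1+\lambda_1^{-2})}{dg}\,.
\end{equation}
Our first result weakens the hypothesis and strengthens the conclusion. Here $\partial W$ is the set of edges with exactly one endpoint in $W$.

\begin{theorem}\label{girth}
There is an absolute constant $c>0$, and for each $\alpha\in(0,1]$ a constant $C_\alpha$, for which the following holds. If $G$ is an infinite $d$-regular graph of girth $g$, with $d\geq 3$, and
\begin{equation}\label{iso}
|\partial W|\geq (d-1)^{-c\alpha g}\,d\,|W|^{\alpha}\qquad\text{for every finite set of vertices }W,
\end{equation}
then
$$ p_c(G)\leq\frac1{d-1}+\frac{C_\alpha}{(d-1)^{1+c\alpha g}}\,. $$
\end{theorem}

Condition \eqref{iso} is an isoperimetric inequality of dimension $1/(1-\alpha)$ whose constant is allowed to be exponentially small. It requires neither non-amenability nor transience. The proof gives $c=1/3600$. In the setting of \eqref{bnp} we obtain a much better exponent.

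\begin{theorem}\label{nonam}
If $G$ is a $d$-regular graph of girth $g$ with $\lambda_1>0$, then
$$ p_c(G)\leq\frac1{d-1}+\frac{384\,g}{\lambda_1^{6}\,(d-1)^{\lceil g/2\rceil}}\,. $$
\end{theorem}

The error cannot decay faster than exponentially. For example, the free product of a $g$-cycle and $d-2$ single edges is non-amenable, uniformly in $g\geq4$. Its clusters are multitype branching processes, and its critical point solves
$$ \frac{\chi}{1+\chi}+\frac{(d-2)p}{1+p}=1,\qquad\text{where }\ \chi=\frac{2(p-p^g)}{1-p}-(g-1)p^g\,. $$
For fixed $d$, the solution exceeds $1/(d-1)$ by a quantity of order $g(d-1)^{-g}$.

The bound \eqref{bnp} was offered as evidence for Schramm's locality conjecture \cite[Conjecture 1.2]{BNP}, which Easo and Hutchcroft \cite{EH} have since proved: if transitive graphs $G_n$ with $p_c(G_n)<1$ converge locally to $G$, then $p_c(G_n)\to p_c(G)$. That theorem allows any limit but needs transitive $G_n$, while \eqref{bnp} needs no symmetry but only allows a tree as the limit. Our next result has neither restriction. Let $B_G(x,R)$ be the subgraph induced by the vertices within distance $R$ of $x$, rooted at $x$. Given a transitive graph $G$ with a vertex $o$, say that $G_n$ \emph{converges uniformly} to $G$ if for each $R$, once $n$ is large, $B_{G_n}(x,R)$ is isomorphic to $B_G(o,R)$ for every vertex $x$ of $G_n$.

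\begin{theorem}\label{local}
Let $G_n$ be infinite graphs, not necessarily transitive, converging uniformly to an infinite transitive graph $G$. Suppose that for some $\gamma>0$, for all $n$ and all finite nonempty sets $W$ of vertices of $G_n$,
$$ |\partial W|\geq\gamma\,(\log|W|)^{200}\,. $$
Then $p_c(G_n)\to p_c(G)$.
\end{theorem}

Some isoperimetric hypothesis is needed, as the cylinders $\Z\times\Z_n$ show. We have not optimized the exponent $200$. A transitive graph with $p_c<1$ has superlinear volume growth, and then $|\partial W|\geq|W|^{1/5}/6$ by Lemma \ref{transiso}. So Theorem \ref{local} contains the theorem of Easo and Hutchcroft, which is not used in the proof. The same lemma lets us drop \eqref{iso} for transitive graphs.

\begin{corollary}\label{trans}
There are absolute constants $c,C>0$ such that every transitive graph of superlinear growth, degree $d$ and girth $g\geq5$ satisfies
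$$ p_c(G)\leq\frac1{d-1}+\frac{C}{(d-1)^{1+cg}}\,. $$
\end{corollary}

Theorems \ref{girth} and \ref{local} both follow from a finite-size criterion, proved in Section \ref{uniform}. The proof of Theorem \ref{nonam}, in Section \ref{nonampf}, does not use it.

\subsection{Further discussion.}
Before \cite{EH}, locality was proved for several classes of transitive graphs, including abelian Cayley graphs \cite{MT}, graphs of uniform exponential growth \cite{H} and graphs of polynomial growth \cite{CMT}. For general unimodular random graphs it is false \cite{BPT}. We know of no earlier improvement of the rate $1/g$ under the hypotheses of \eqref{bnp}.

Hartarsky, Severo and Teixeira \cite{HST} recently showed that isoperimetry determines the order of magnitude of $p_c$. Their results give $p_c\leq C(\alpha,\gamma)/d$ when $|\partial W|\geq\gamma d|W|^\alpha$ for all finite $W$, and $p_c\leq C/d$ for transitive graphs of superlinear growth. The last constant cannot in general be replaced by $1+o(1)$ as $d\to\infty$ (see \cite[Figure 5]{EH}). By Corollary \ref{trans}, it can once cycles of length three and four are excluded.

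The closest work in method is the proof of supercritical sharpness by Diskin, Easo, Radhakrishnan, Sudakov and Tassion \cite{DERST}. From it we take three ideas: to count the edges at which a set touches the cluster of infinity, to look for vertices midway between the two, and to measure a set by its minimal cut. They start from an infinite cluster, whereas we have to build one. The new step is Lemma \ref{square}. Roughly, if large clusters have $L$ touching edges, then a midway cluster has about $L$ on each side. It is therefore absorbed at rate $L$, and brings $L$ new touching edges with it. So a small sprinkling turns $L$ into $L^2$. This gain allows us to double the size of the clusters repeatedly at a summable cost.

We use the Harris and BK inequalities and Russo's formula without comment; see \cite{Gr}.

\section{Uniform connection probability}\label{uniform}
The aim of this section is the following criterion. For a set of vertices $S$, put $\C(S)=\bigcup_{x\in S}\C(x)$.

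\begin{proposition}\label{crit}
There is an absolute constant $k_0$ with the following property. Let $G$ be an infinite graph with degrees at most $d$, let $p\in(0,1)$, and let $k\geq k_0$ and $n_0,N\geq1$ be integers. Suppose that
\begin{itemize}
\item[(a)] $\prob_p(|\C(x)|\geq N)\geq 2/k$ for every vertex $x$;
\item[(b)] $\prob_p(|\C(S)|<N)\leq\exp(-k^{40})$ for every finite $S$ with $|S|\geq n_0$;
\item[(c)] $|\partial W|\geq dn_0(k+j)^{180}$ for every integer $j\geq0$ and every finite $W$ with $|W|\geq2^jN$.
\end{itemize}
Then $p_c(G)\leq(1+6/k)p$.
\end{proposition}

We work in continuous time. A \emph{network} is a finite multigraph whose edges carry independent Poisson clocks with given rates. An edge is \emph{$t$-open} if its clock rings in $[0,t]$. For disjoint vertex sets $X$ and $Y$, let $w(X,Y)$ be the total rate of the edges between them. The first lemma is a standard kind of sprinkling estimate; compare \cite{GM}, \cite{DERST} and \cite[(3.4)]{SXZ}.

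\begin{lemma}\label{glue}
In any network, let $D_t(S)$ be the set of vertices joined to $S$ by $t$-open paths. For $0<\eta\leq t$, any vertices $y,z$ and any possible value $D$ of $D_t(y)$,
$$ \prob\big(z\in D_{t+\eta}(y)\mid D_t(y)=D\big)\geq\frac\eta t\,\prob\big(z\in D_t(D)\big)\,. $$
\end{lemma}
\begin{proof}
We may assume $z\notin D$. Let $Z$ be the cluster of $z$ at time $t$ in the network with $D$ removed. It is independent of the event $\{D_t(y)=D\}$. Using the rings in $(t,t+\eta]$, the left side is at least $\E[1-e^{-\eta w(D,Z)}]$. The probability on the right equals $\E[1-e^{-tw(D,Z)}]$. The lemma follows since $s\mapsto1-e^{-sw}$ is concave and vanishes at $0$.
\end{proof}

Fix $G$, $p$ and a finite set of vertices $\Lambda$. Contract the complement of $\Lambda$ to a single vertex $*$, deleting loops. Give each remaining edge the rate $J=-\log(1-p)$, and call these edges \emph{ordinary}. Given $h>0$, add a \emph{ghost} edge of rate $h$ from each vertex of $\Lambda$ to $*$, as in \cite{AB}. Let $\C_t(S)$ be the set of vertices joined to $S$ by paths of $t$-open ordinary edges. Write $S\nlr_t*$ if there is no $t$-open path from $S$ to $*$, even when ghost edges are allowed. For $S\subset\Lambda$ define
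$$ \kappa(S)=J\min\{|\partial W|\,:\,S\subset W\subset\Lambda\}\,, $$
which is increasing in $S$. If $*\in S$ we set $|S|=\kappa(S)=\infty$. With this convention,
\begin{equation}\label{ghost}
\prob(S\nlr_t*\mid\text{ordinary clocks})=\exp\big(-th|\C_t(S)|\big)\,.
\end{equation}

In the next two lemmas, $t,\eta,\theta,m,L$ are positive numbers with
\begin{equation}\label{param}
1\leq t\leq t+5\eta\leq2,\qquad\theta\leq1,\qquad\eta m\geq1,\qquad\eta L\geq2,
\end{equation}
and we assume that
\begin{align}
\prob\big(\kappa(\C_t(x))\geq m\big)&\geq\theta&&\text{for all }x\in\Lambda,\label{H1}\\
\prob(S\nlr_t*)&\leq e^{-L}&&\text{for all }S\subset\Lambda\text{ with }\kappa(S)\geq m.\label{H2}
\end{align}
Put $\ell=\theta\eta L/16$ and $M=\ell^2/2=\theta^2\eta^2L^2/512$.

\begin{lemma}\label{bridge}
Let $A\subset\Lambda$ satisfy $\kappa(A)\geq mL^2$. Let $K$ be a set of vertices containing $*$ and disjoint from $A$, and let $H=\Lambda\setminus(A\cup K)$. Define
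$$ Q_s(A,K)=\E\sum_Dw(A,D)\,w(D,K)\,, $$
where $D$ runs over the clusters at time $s$ of the network induced on $H$. Then $w(A,K)+Q_s(A,K)\geq M$ for all $s\geq t+3\eta$.
\end{lemma}
\begin{proof}
For $S\subset H$, let $D_s(S)$ be the set of vertices joined to $S$ by $s$-open paths inside $H$, and put
$$ a_s(S)=\E\,w(A,D_s(S))\,,\qquad b_s(S)=\E\,w(D_s(S),K)\,. $$
Both are increasing in $s$ and in $S$. We have $Q_s=\sum_{x\in H}w(A,x)b_s(x)$, so $Q_s$ is increasing too. Summing Lemma \ref{glue} over $z$ with weights $w(z,K)$ gives
\begin{equation}\label{sprinkle}
b_{s+\eta}(y)\geq\frac\eta2\sum_D\prob(D_s(y)=D)\,b_s(D)\qquad\text{for }1\leq s\leq2,
\end{equation}
and the same holds for $a$. Call a set $D$ \emph{small} if $\kappa(D)<m$, and let
$$ \hat a(y)=\E\big[w(A,D_t(y));\,D_t(y)\text{ small}\big]\,,\qquad
\hat b(y)=\E\big[w(D_t(y),K);\,D_t(y)\text{ small}\big]\,. $$

We first show that every $y\in H$ satisfies
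\begin{equation}\label{dichotomy}
\hat a(y)+\hat b(y)\geq\theta/4\qquad\text{or}\qquad a_{t+\eta}(y)+b_{t+\eta}(y)\geq2\ell\,.
\end{equation}
If $D_t(y)$ is small and $\C_t(y)$ is not, then some edge from $D_t(y)$ to $A\cup K$ is $t$-open. This has probability at most $t(\hat a(y)+\hat b(y))$. So if the first alternative fails, then by \eqref{H1} the set $D_t(y)$ is not small with probability at least $\theta/2$. For any $D\subset H$ which is not small, \eqref{H2} and Jensen's inequality give
$$ e^{-L}\geq\prob(D\nlr_t*)\geq\E\,e^{-tw(D_t(D),A\cup K)}\geq e^{-t(a_t(D)+b_t(D))}\,, $$
whence $a_t(D)+b_t(D)\geq L/2$. The second alternative now follows from \eqref{sprinkle}.

Let $U$ consist of $A$ together with all $y\in H$ for which $\hat a(y)\geq\theta/8$ or $a_{t+\eta}(y)\geq\ell$. By \eqref{dichotomy}, each $z\in H\setminus U$ has $\hat b(z)\geq\theta/8$ or $b_{t+\eta}(z)\geq\ell$. Since $\ell\geq\theta/8$, in all cases
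\begin{equation}\label{weak}
a_{t+\eta}(y)\geq\theta/8\ \text{ for }y\in H\cap U,\qquad b_{t+\eta}(z)\geq\theta/8\ \text{ for }z\in H\setminus U.
\end{equation}

By Menger's theorem there are $\kappa(A)/J$ edge-disjoint paths of ordinary edges from $A$ to $*$. On each of them, mark one edge $(y,z)$ with $y\in U$ and $z\notin U$. The marked edges have total rate $\kappa(A)$. A path that meets a set $D\subset\Lambda$ must cross $\partial W$ whenever $D\subset W\subset\Lambda$. Hence
\begin{equation}\label{few}
\text{the marked edges with an endpoint in $D$ have total rate at most }\kappa(D).
\end{equation}
Each marked edge $(y,z)$ has at least one of the following six types:
\begin{itemize}
\item[(1)] $y\in A$ and $z\in K$;
\item[(2)] $y\in A$ and $z\in H$;
\item[(2$'$)] $y\in H$ and $z\in K$;
\item[(3)] $y,z\in H$ and $\hat a(y)\geq\theta/8$;
\item[(3$'$)] $y,z\in H$ and $\hat b(z)\geq\theta/8$;
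\item[(4)] $y,z\in H$, $a_{t+\eta}(y)\geq\ell$ and $b_{t+\eta}(z)\geq\ell$.
\end{itemize}
For some type, the set $F$ of marked edges of that type has total rate $f\geq mL^2/6$. The primed types are treated like the unprimed ones, with $A,a,y$ and $K,b,z$ interchanged, so there are four cases. Note that \eqref{param} gives $\eta\leq1/5$, $m\geq5$ and $L\geq10$.

For type (1) we have $w(A,K)\geq f\geq M$. For type (2), \eqref{weak} gives $Q_{t+\eta}\geq f\theta/8\geq M$.

For type (3), let $f(D)$ be the total rate of the edges $(y,z)\in F$ with $y\in D$. If one of these edges rings in $(t+\eta,t+2\eta]$, then $D_{t+2\eta}(D)$ contains $D_{t+\eta}(z)$. Such rings are independent of the configuration at time $t+\eta$. If $D$ is small then $f(D)<m$ by \eqref{few}, so \eqref{weak} and $\eta m\geq1$ yield
$$ b_{t+2\eta}(D)\geq\big(1-e^{-\eta f(D)}\big)\frac\theta8\geq\frac{\theta f(D)}{16m}\,. $$
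Now apply \eqref{sprinkle} with $s=t+2\eta$, and use $D_{t+2\eta}(x)\supset D_t(x)$. With $D$ running over the clusters of $H$ at time $t$, we get
\begin{align*}
Q_{t+3\eta}&\geq\frac\eta2\,\E\sum_Dw(A,D)\,b_{t+2\eta}(D)\geq\frac{\eta\theta}{32m}\,\E\sum_{D\text{ small}}w(A,D)f(D)\\
&=\frac{\eta\theta}{32m}\sum_{(y,z)\in F}J\,\hat a(y)\geq\frac{\eta\theta^2f}{256m}\geq\frac{\eta\theta^2L^2}{1536}\geq M\,.
\end{align*}

For type (4), some edge of $F$ rings in $(t+\eta,t+2\eta]$ with probability $1-e^{-\eta f}\geq1/2$. Condition on the first such edge being $(y,z)$. Then $D_{t+\eta}(y)$ and $D_{t+\eta}(z)$ lie in a single cluster at time $t+2\eta$, and by Harris' inequality
$$ \E\big[w(A,D_{t+\eta}(y))\,w(D_{t+\eta}(z),K)\big]\geq a_{t+\eta}(y)\,b_{t+\eta}(z)\geq\ell^2\,. $$
Hence $Q_{t+2\eta}\geq\ell^2/2=M$.
\end{proof}

\begin{lemma}\label{square}
Under \eqref{param}, \eqref{H1} and \eqref{H2}, every $S\subset\Lambda$ satisfies
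$$ \prob\big(\kappa(\C_t(S))\geq mL^2,\ S\nlr_{t+5\eta}*\big)\leq\exp\big(-2^{-10}\theta^2\eta^4L^2\big)\,. $$
\end{lemma}
\begin{proof}
Fix $A\subset\Lambda$ with $\kappa(A)\geq mL^2$. Let $K_s$ be the cluster of $*$ at time $s$ in the network with $A$ removed, ghost edges included, and put $\psi_A(s)=\E\,w(A,K_s)$. Any other cluster $D$ of this network merges with $K_s$ at rate $w(D,K_s)$, and the merger adds $w(A,D)$ to $w(A,K_s)$. The event $\{K_s=K\}$ depends only on edges with an endpoint in $K$. Therefore
$$ \psi_A'(s)=\sum_K\prob(K_s=K)\,Q_s(A,K)\,. $$
By Lemma \ref{bridge}, $\psi_A(s)+\psi_A'(s)\geq M$ for $s\geq t+3\eta$. Multiplying by $e^s$ and integrating,
\begin{equation}\label{touch}
\psi_A(s)\geq M(1-e^{-\eta})\geq M\eta/2\qquad\text{for }s\geq t+4\eta.
\end{equation}

Let $\mathcal E$ be the event $\kappa(\C_t(S))\geq mL^2$, and let $u(s)=\prob(\mathcal E,\,S\nlr_s*)$ for $s\geq t$. Let $A_s$ be the set of vertices joined to $S$ at time $s$, ghost edges included. For $A\subset\Lambda$, the event $\mathcal E\cap\{A_s=A\}$ depends only on edges with an endpoint in $A$, and it is empty unless $\kappa(A)\geq mL^2$. On this event, $S$ becomes joined to $*$ at rate $w(A,K_s)$. Thus, by \eqref{touch},
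$$ -u'(s)=\sum_{A\subset\Lambda}\prob(\mathcal E,\,A_s=A)\,\psi_A(s)\geq\frac{M\eta}2\,u(s)\qquad\text{for }s\geq t+4\eta. $$
It follows that $u(t+5\eta)\leq\exp(-M\eta^2/2)$, as required.
\end{proof}

\noindent{\bf Proof of Proposition \ref{crit}.}
All numerical inequalities below hold once $k_0$ is a large enough absolute constant. For $j\geq1$ let $L_j=j^{40}$ and $m_j=Jdn_0j^{180}$. For $j\geq k$ let
$$ N_j=2^{j-k}N\,,\qquad t_j=1+\sum_{l=k}^{j-1}\frac5{l^2}\leq1+\frac6k\,. $$
By (c) and the bound $|\partial S|\leq d|S|$,
\begin{equation}\label{sizes}
|S|\geq N_j\ \Longrightarrow\ \kappa(S)\geq m_j\,,\qquad\qquad\kappa(S)\geq m_1\ \Longrightarrow\ |S|\geq n_0\,.
\end{equation}
Condition (c) also forces $N>n_0$. A set of $n_0$ vertices has all its boundary edges closed with probability at least $e^{-m_1}$, so (b) gives $m_1\geq1$. Since $|\C_1(S)|$ stochastically dominates $|\C(S)|$ under $\prob_p$, the bounds (a) and (b) hold for $\C_1$.

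We prove by induction on $j\geq k$ that
\begin{equation}\label{step}
\prob\big(\kappa(\C_{t_j}(S))\geq m_j,\ |\C_{t_{j+1}}(S)|<N_{j+1}\big)\leq e^{-L_j}\qquad\text{for all }S\subset\Lambda.
\end{equation}
This statement involves only ordinary edges, so we may choose $h$ afresh at each step. Assume it for the indices $k,\dots,j-1$ (there are none if $j=k$). By (a), \eqref{sizes} and a union bound,
\begin{equation}\label{point}
\prob\big(|\C_{t_j}(x)|\geq N_j\big)\geq\frac2k-\sum_{l\geq k}e^{-L_l}\geq\frac1k\qquad\text{for all }x\in\Lambda.
\end{equation}
Let $i=\lceil j^{2/3}\rceil<j$. Every $S\subset\Lambda$ with $\kappa(S)\geq m_i$ satisfies
$$ \prob\big(|\C_{t_j}(S)|<N_j\big)\leq3e^{-L_i}\,. $$
Indeed, if $i\geq k$, sum \eqref{step} over the indices $i,\dots,j-1$, using \eqref{sizes} to pass from each index to the next. If $i<k$, then $|S|\geq n_0$, and we start from (b) and sum over $k,\dots,j-1$.

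Take $h=L_i/N_j$. For the same sets $S$, \eqref{ghost} gives $\prob(S\nlr_{t_j}*)\leq4e^{-L_i}\leq e^{-L_i/2}$. Together with \eqref{point} and \eqref{sizes}, this shows that \eqref{H1} and \eqref{H2} hold with
$$ t=t_j,\qquad\eta=j^{-2},\qquad\theta=1/j,\qquad m=m_i,\qquad L=L_i/2\,. $$
These values satisfy \eqref{param}. Also $t+5\eta=t_{j+1}$, and $mL^2\leq m_1i^{260}\leq m_j$ because $260\cdot\frac23<180$. By Lemma \ref{square} and \eqref{ghost}, for every $S\subset\Lambda$ the left side of \eqref{step} is at most
$$ \exp\big(2hN_{j+1}-2^{-12}j^{-10}L_i^2\big)\leq\exp\big(4j^{40}-2^{-12}j^{43}\big)\leq e^{-L_j}\,. $$
This completes the induction, so \eqref{point} holds for all $j\geq k$.

When $N_j>|\Lambda|$, \eqref{point} says that $x$ is joined to the complement of $\Lambda$ by $t_j$-open ordinary edges with probability at least $1/k$. An ordinary edge is $t_j$-open with probability $1-(1-p)^{t_j}\leq(1+6/k)p$. Letting $\Lambda$ exhaust $G$ finishes the proof.\qed

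\section{Proof of Theorem \ref{girth}}\label{girthpf}
Let $G$ be $d$-regular of girth $g$, and put
$$ r=\lceil g/2\rceil-1\geq g/4\,,\qquad\Delta=(d-1)^r\,. $$
Since $2r<g$, the non-backtracking paths of length at most $r$ from a given vertex have distinct endpoints. We use this to verify (a) and (b) of Proposition \ref{crit} with $N$ a power of $\Delta$. Fix $0<\eps\leq1/4$ and let $p_0=(1+\eps)/(d-1)$. The first lemma compares a cluster with a branching non-backtracking walk, as Nachmias \cite{N} did for finite graphs.

\begin{lemma}\label{branch}
If $N^2\leq\Delta$, then $\prob_{p_0}(|\C(x)|\geq N)\geq\eps/4$ for every vertex $x$.
\end{lemma}
\begin{proof}
Start a particle at $x$, regarded as having arrived along some fixed edge. Each particle sends a child along each of the $d-1$ edges other than the one it arrived by, independently with probability $p_0$. Order siblings uniformly at random. The family tree $T$ is a supercritical Galton--Watson tree. Its survival probability $\vartheta>0$ satisfies
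$$ 1-\vartheta=(1-p_0\vartheta)^{d-1}\leq\frac1{1+(1+\eps)\vartheta}\,, $$
so $\vartheta\geq\eps/(1+\eps)\geq\eps/2$.

Condition on $T$, and take particles $u\neq v$ with $u$ at least as far as $v$ from their last common ancestor. If $u$ is within $r$ generations of this ancestor, then $u$ and $v$ occupy different vertices. Otherwise, given the earlier steps leading to $u$ and the position of $v$, the last $r$ steps leading to $u$ are uniform among $\Delta$ choices with distinct endpoints. In either case $u$ and $v$ share a vertex with probability at most $1/\Delta$. So with probability at least $\vartheta(1-\binom N2/\Delta)\geq\eps/4$, there are at least $N$ particles and the first $N$ in breadth-first order occupy distinct vertices.

Now generate the particles in breadth-first order, using the percolation state of an edge the first time it is examined and an independent coin on later occasions. If a child is sent along a previously examined edge, then either the child or its parent shares a vertex with an earlier particle. On the event above this does not happen for the first $N$ particles, so they all lie in $\C(x)$.
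\end{proof}

The next lemma takes the place of the escape estimate of \cite{BNP}, and needs no spectral gap. Given finite sets $A\subset B$, an \emph{exit path} of length $l$ is a non-backtracking path $(x_0,\dots,x_l)$ with $x_0\in A$, with $x_1,\dots,x_l\notin A$ and with $x_l\notin B$.

\begin{lemma}\label{exit}
If $|B|\leq\Delta/2$, then for some $1\leq l\leq r$ there are at least $d(d-1)^{l-1}|A|/(2r)$ exit paths of length $l$. In particular, $|\partial A|\geq d|A|/(2r)$ whenever $|A|\leq\Delta/2$.
\end{lemma}
\begin{proof}
From each vertex of $A$ there are $d(d-1)^{r-1}\geq\Delta$ non-backtracking paths of length $r$, and at least half of them end outside $B$. The part of such a path from its last visit to $A$ onwards is an exit path. An exit path of length $l$ arises in this way at most $(d-1)^{r-l}$ times. The first claim follows by averaging over $l$. For the second, take $B=A$ and note that each edge of $\partial A$ begins at most $(d-1)^{l-1}$ exit paths of length $l$.
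\end{proof}

\begin{lemma}\label{sets}
If $40N^2\leq\eps\Delta$ and $p=(1+2\eps)/(d-1)$, then every finite set $S$ satisfies
$$ \prob_p(|\C(S)|<N)\leq\exp\Big(-\frac{\eps^3|S|}{128r^2}\Big)\,. $$
\end{lemma}
\begin{proof}
Fix $A$ with $|A|<N$. For $y\notin A$, let $\C^A(y)$ be the cluster of $y$ in $G\setminus A$. Put
$$ B=A\cup\big\{y\notin A\,:\,\prob_{p_0}(|\C^A(y)|\geq N)<\eps/8\big\}\,. $$
By Lemma \ref{branch}, each $y\in B\setminus A$ satisfies $|\C^A(y)|<N\leq|\C(y)|$ with probability at least $\eps/8$. The number of vertices with this property is at most $N$ times the number of open edges in $\partial A$, so its mean is at most $p_0dN^2\leq2N^2$. Hence $|B|\leq N+16N^2/\eps\leq\Delta/2$.

Take $l$ from Lemma \ref{exit}. Let $e=(x,y)\in\partial A$ with $x\in A$, and let $n_e$ be the number of exit paths of length $l$ that begin with $e$. Let $Z$ count those whose last $l-1$ edges are open under $\prob_{p_0}$. These paths form a tree, so
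$$ \E Z=n_ep_0^{l-1}\,,\qquad\E Z^2\leq\E Z\sum_{i=0}^{l-1}(1+\eps)^i\leq r(1+\eps)^{l-1}\,\E Z\,. $$
Exit paths end outside $B$, so Harris' inequality gives $\E[Z;\,|\C^A(y)|\geq N]\geq\frac\eps8\E Z$. By Cauchy--Schwarz and Lemma \ref{exit},
\begin{equation}\label{boundary}
\sum_{(x,y)\in\partial A}\prob_{p_0}(|\C^A(y)|\geq N)\geq\sum_{e\in\partial A}\frac{\eps^2n_e}{64r(d-1)^{l-1}}\geq\frac{\eps^2d|A|}{128r^2}\,.
\end{equation}

Let $u(q)=\prob_q(|\C(S)|<N)$. If $\C(S)=A$ with $|A|<N$, then each $(x,y)\in\partial A$ with $|\C^A(y)|\geq N$ is pivotal for this event. The event $\{\C(S)=A\}$ is independent of the edges of $G\setminus A$. So Russo's formula and \eqref{boundary} give
$$ -u'(q)\geq\frac{\eps^2d|S|}{128r^2}\,u(q)\qquad\text{for }q\geq p_0. $$
Integrating from $p_0$ to $p$ proves the lemma.
\end{proof}

\noindent{\bf Proof of Theorem \ref{girth}.}
Take $c=1/3600$, so that $(d-1)^{c\alpha g}\leq\Delta^{\alpha/900}$. We may assume that $\Delta$ exceeds a constant depending on $\alpha$, since otherwise the claim follows from $p_c\leq1$ by enlarging $C_\alpha$. Set
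$$ k=\lfloor\Delta^{\alpha/900}\rfloor,\qquad\eps=8/k,\qquad p=\frac{1+2\eps}{d-1},\qquad n_0=k^{45},\qquad N=\lceil\Delta^{1/3}\rceil\,. $$
For large $\Delta$ we have $k\geq k_0$, $\eps\leq1/4$, $40N^2\leq\eps\Delta$ and $r\leq\log_2\Delta\leq k$. Condition (a) of Proposition \ref{crit} follows from Lemma \ref{branch}. Condition (b) follows from Lemma \ref{sets}, since $\eps^3n_0/(128r^2)=4k^{42}/r^2\geq k^{40}$. If $2^jN\leq|W|<\infty$, then \eqref{iso} gives
$$ |\partial W|\geq d\,\Delta^{\alpha/3-\alpha/900}\,2^{\alpha j}\geq d\,k^{225}\,2^{\alpha j}\geq dn_0(k+j)^{180}\,. $$
Here the last step uses $(1+j/k)^{180}\leq e^{180j/k}\leq2^{\alpha j}$, valid when $k\geq180/(\alpha\log2)$. This is condition (c). We conclude that
$$ (d-1)\,p_c(G)\leq(1+6/k)(1+16/k)\leq1+50\Delta^{-\alpha/900}\leq1+50(d-1)^{-c\alpha g}\,, $$
which proves the theorem.\qed

\section{Proof of Theorem \ref{nonam}}\label{nonampf}
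We keep the exploration used in \cite{BNP}, but follow each new cluster for a number of steps that is exponential in $g$. Let $r$ and $\Delta$ be as in Section \ref{girthpf}, and write $\lambda=\lambda_1$ and $p=1/(d-1)$. Let $\NB_l(x,y)$ be the number of non-backtracking paths of length $l$ from $x$ to $y$, and put
$$ \sigma=\sup_x\sum_{l\geq1}l\,p^l\,\NB_l(x,x)\,. $$

We use a standard coupling, as in Nachmias and Peres \cite{NP}. Lift a simple random walk on $G$ to the covering tree, and project back the ray from its starting point to the end it converges to. The result is a non-backtracking random walk, whose position at time $s$ is visited by the simple random walk at some time $t\geq s$.

\begin{lemma}\label{loops}
We have $\sigma\leq3g/(\lambda^3\Delta)$.
\end{lemma}
\begin{proof}
By the coupling, $\NB_s\leq d(d-1)^{s-1}\sum_{t\geq s}P^t$ entrywise for $s\geq1$. Since $P$ is symmetric with nonnegative entries, $\|P\|=1-\lambda$. So $\|\NB_s\|\leq\frac32(d-1)^s(1-\lambda)^s/\lambda$. There are no closed non-backtracking paths of length $1,\dots,2r$. For $l=2r+s$, cutting off the first and last $r$ steps gives
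$$ \NB_l(x,x)\leq\langle\NB_r1_x,\NB_s\NB_r1_x\rangle\leq d(d-1)^{r-1}\|\NB_s\|\,, $$
because $\NB_r1_x$ is the indicator of a set of $d(d-1)^{r-1}$ vertices. Therefore
$$ \sigma\leq\frac9{4\lambda\Delta}\sum_{s\geq1}(2r+s)(1-\lambda)^s\leq\frac{9(2r+1)}{4\lambda^3\Delta}\,, $$
and $2r+1\leq g$.
\end{proof}

Given a finite nonempty set $A$, call a directed edge $(x,y)$ with $x\in A$ \emph{good} if the non-backtracking walk with first step $(x,y)$ avoids $A$ at all positive times with probability at least $\lambda/2$. By \cite[Lemma 2.1]{BNP}, simple random walk started at a uniform vertex of $A$ avoids $A$ at all positive times with probability at least $\lambda$. By the coupling, so does the non-backtracking walk. Hence there are at least $\lambda d|A|/2$ good edges.

\begin{lemma}\label{gain}
Let $(x,y)$ be good for $A$ and let $T=\lfloor\lambda/(8\sigma)\rfloor$. Let $Y$ be the set of vertices joined to $y$ by open paths in $G\setminus A$ of length at most $T$. Then $\E_p|Y|\geq\lambda^2/(32\sigma)$.
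\end{lemma}
\begin{proof}
Fix $0\leq t\leq T$ and consider the $(d-1)^t$ non-backtracking paths $\pi=(\pi_0,\dots,\pi_t)$ with $\pi_0=y$ that continue the edge $(x,y)$. A fraction at least $\lambda/2$ of them avoid $A$. A fraction at most $t\sigma$ fail to be self-avoiding, as we see by summing over the time at which a loop starts. So the expected number which are open, self-avoiding and disjoint from $A$ is at least $\lambda/2-t\sigma$.

Call an open self-avoiding $\pi$ \emph{redundant} if another open self-avoiding path has the same endpoints. In that case, for some $i<j$, there is an open self-avoiding path from $\pi_j$ to $\pi_i$ that shares no edge with $\pi$. Appending it to $(\pi_i,\dots,\pi_j)$ gives a closed non-backtracking path at $\pi_i$, of some length $l$. There are $(d-1)^i$ choices of $(\pi_0,\dots,\pi_i)$, then at most $l\,\NB_l(\pi_i,\pi_i)$ choices of the closed path and of $j$, then $(d-1)^{t-j}$ choices of the rest of $\pi$. Each configuration is open with probability $p^{i+l+t-j}$. Summing over $l$ and over $i<t$, the expected number of redundant paths of length $t$ is at most $t\sigma$.

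Open self-avoiding paths from $y$ that are not redundant have distinct endpoints. Hence $\E_p|Y|\geq\sum_{t=0}^T(\lambda/2-2t\sigma)\geq(T+1)\lambda/4\geq\lambda^2/(32\sigma)$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{nonam}.}
Let $\eta=128\sigma/(\lambda^3d)$. By Lemma \ref{loops} and $d\Delta\geq(d-1)^{\lceil g/2\rceil}$, it suffices to show that $p_c\leq p+\eta$. We may assume $\eta<1$. Take independent percolations with parameters $p$ and $\eta$, and let $A_0$ be the union of the $p$-clusters of a finite set $S$.

At step $i\geq1$, stop if $A_{i-1}$ is infinite or if all its good edges have been tested. Otherwise choose an untested good edge $(x,y)$ and test whether it is $\eta$-open. If it is, form $A_i$ by adding the $p$-cluster of $y$ to $A_{i-1}$, and put $\xi_i=|Y|$, with $Y$ as in Lemma \ref{gain}. If it is not, put $A_i=A_{i-1}$ and $\xi_i=0$. Once the process has stopped, put $\xi_i=4/(\lambda d)$.

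The set $A_{i-1}$ is a union of $p$-clusters, and the $p$-states of the edges of $G\setminus A_{i-1}$ are unexplored. So by Lemma \ref{gain}, each $\xi_i$ has conditional mean at least $4/(\lambda d)$ given the past. Moreover the $\xi_i$ are uniformly bounded.

Suppose the process stops after $i$ tests with $A_i$ finite. Then $\lambda d|A_i|/2\leq i$, and so
$$ |S|+\xi_1+\dots+\xi_i\leq\frac{2i}{\lambda d}\,. $$
This requires $i\geq\lambda d|S|/2$. By the Azuma--Hoeffding inequality it has probability at most $e^{-c'i}$, where $c'>0$ does not depend on $S$ or $i$. For large $|S|$ these probabilities sum to less than $1$. Thus $\bigcup_iA_i$ is infinite with positive probability, and then the union of the two percolations has an infinite cluster.\qed

\section{Proof of Theorem \ref{local}}\label{localpf}
Let $d$ be the degree of $G$. Then $G_n$ is $d$-regular for large $n$.

The lower bound is standard. For $p<p_c(G)$, the mean cluster size in $G$ is finite \cite{AB,DT}. So for some $R\geq1$, the expected number $\varphi$ of vertices at distance $R$ from $o$ that are joined to $o$ inside $B_G(o,R)$ is less than $1$. For large $n$ the same holds at every vertex of $G_n$. By the BK inequality, the cluster of a vertex of $G_n$ then reaches distance $jR$ with probability at most $\varphi^j$. Hence $\liminf p_c(G_n)\geq p_c(G)$.

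For the upper bound we may assume $p_c(G)<1$. Fix $p\in(p_c(G),1)$, let $\theta=\prob_p(|\C(o)|=\infty)>0$ in $G$, and fix an integer $k\geq\max(k_0,2/\theta)$. Choose an integer $q$, and then an integer $R$, so that in $G$
$$ (1-\theta)^q+q\,\prob_p(R\leq|\C(o)|<\infty)\leq\exp(-k^{40})\,. $$
Put $n_0=q\,|B_G(o,2R)|$, and choose $N\geq2R$ so large that
$$ \gamma\big(\log(2^jN)\big)^{200}\geq dn_0(k+j)^{180}\qquad\text{for all }j\geq0. $$
Take $n$ so large that all balls of radius $N$ in $G_n$ are isomorphic to $B_G(o,N)$. We check the conditions of Proposition \ref{crit} for $G_n$.

Condition (c) holds by the choice of $N$. For any integer $s\geq1$, the event $|\C(x)|\geq s$ is determined by the ball of radius $s$ about $x$. So for $s\leq N$ it has the same probability in $G_n$ as in $G$, and (a) follows. Finally, a set $S$ with $|S|\geq n_0$ contains vertices $x_1,\dots,x_q$ at mutual distances greater than $2R$. The events $|\C(x_i)|\geq R$ are independent, and each has probability at least $\theta$. If $|\C(S)|<N$, then either none of them occurs, or $R\leq|\C(x_i)|<N$ for some $i$. This gives (b).

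Thus $p_c(G_n)\leq(1+6/k)p$ for all large $n$. Letting $k\to\infty$ and $p\downarrow p_c(G)$ completes the proof.\qed

\medskip
It remains to justify the statements about transitive graphs. We use the inequality of Coulhon and Saloff-Coste \cite{CS}, in the form valid for all infinite transitive graphs (see \cite{LMS}): if $W$ is finite and nonempty and $|B_G(o,R)|\geq2|W|$, then
\begin{equation}\label{csc}
|\partial W|\geq\frac{|W|}{2R}\,.
\end{equation}
Structure theory gives sharper bounds than the next lemma (see \cite{HST}), but an elementary one suffices.

\begin{lemma}\label{transiso}
Let $G$ be transitive with superlinear growth. Let $\rho\geq0$ be an integer and let $1\leq v\leq|B_G(o,\rho)|$. Then every finite $W$ with $|W|\geq v/2$ satisfies
$$ |\partial W|\geq\frac{v^{4/5}|W|^{1/5}}{6(2\rho+1)}\,. $$
In particular, $|\partial W|\geq|W|^{1/5}/6$ for every finite $W$.
\end{lemma}
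\begin{proof}
By transitivity and compactness, $G$ contains a bi-infinite geodesic. Since the growth is superlinear, there are vertices arbitrarily far from it. Given $R\geq0$, take a vertex $z$ at distance exactly $2R+1$ from the geodesic, and let $x$ be a nearest point of the geodesic. Consider $x$, $z$ and the two points of the geodesic at distance $2R+1$ from $x$. The balls of radius $R$ about these four points are disjoint and lie in $B_G(x,3R+1)$. So $|B_G(o,3R+1)|\geq4|B_G(o,R)|$.

Iterating, $|B_G(o,R_i)|\geq4^iv$, where $2R_i+1=3^i(2\rho+1)$. Take the least $i\geq0$ with $4^iv\geq2|W|$. Then $3^i\leq(4^i)^{4/5}\leq(8|W|/v)^{4/5}\leq6(|W|/v)^{4/5}$, and \eqref{csc} with $R=R_i$ gives the bound. The last claim is the case $\rho=0$, $v=1$.
\end{proof}

\noindent{\bf Proof of Corollary \ref{trans}.}
Here $d\geq3$ and $r\geq2$, so $\Delta^{4/5}\geq(d-1)^{8/5}\geq d$. Use Lemma \ref{exit} when $|W|\leq\Delta/2$, and Lemma \ref{transiso} with $\rho=r$ and $v=\Delta$ otherwise. In both cases $|\partial W|\geq d|W|^{1/5}/(6g)$. If $(d-1)^g$ exceeds an absolute constant, this implies \eqref{iso} with $\alpha=1/5$, and Theorem \ref{girth} applies. The finitely many remaining pairs $(d,g)$ are covered by enlarging $C$.\qed

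\begin{thebibliography}{99}

\bibitem{AB} M. Aizenman and D. J. Barsky, Sharpness of the phase transition in percolation models, {\em Comm. Math. Phys.} {\bf 108} (1987), 489--526.

\bibitem{BNP} I. Benjamini, A. Nachmias and Y. Peres, Is the critical percolation probability local?, {\em Probab. Theory Related Fields} {\bf 149} (2011), 261--269.

\bibitem{BPT} D. Beringer, G. Pete and \'A. Tim\'ar, On percolation critical probabilities and unimodular random graphs, {\em Electron. J. Probab.} {\bf 22} (2017).

\bibitem{CMT} D. Contreras, S. Martineau and V. Tassion, Locality of percolation for graphs with polynomial growth, {\em Electron. Commun. Probab.} {\bf 28} (2023).

\bibitem{CS} T. Coulhon and L. Saloff-Coste, Isop\'erim\'etrie pour les groupes et les vari\'et\'es, {\em Rev. Mat. Iberoamericana} {\bf 9} (1993), 293--314.

\bibitem{DERST} S. Diskin, P. Easo, R. R. Radhakrishnan, B. Sudakov and V. Tassion, Supercritical sharpness of percolation, arXiv:2603.03257.

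\bibitem{DT} H. Duminil-Copin and V. Tassion, A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model, {\em Comm. Math. Phys.} {\bf 343} (2016), 725--745.

\bibitem{EH} P. Easo and T. Hutchcroft, The critical percolation probability is local, arXiv:2310.10983.

\bibitem{Gr} G. R. Grimmett, {\em Percolation}, 2nd edition, Springer, Berlin, 1999.

\bibitem{GM} G. R. Grimmett and J. M. Marstrand, The supercritical phase of percolation is well behaved, {\em Proc. Roy. Soc. London Ser. A} {\bf 430} (1990), 439--457.

\bibitem{HST} I. Hartarsky, F. Severo and A. Teixeira, Weighted isoperimetry implies percolation, arXiv:2609.07768.

\bibitem{H} T. Hutchcroft, Locality of the critical probability for transitive graphs of exponential growth, {\em Ann. Probab.} {\bf 48} (2020), 1352--1371.

\bibitem{LMS} R. Lyons, B. J. Morris and O. Schramm, Ends in uniform spanning forests, {\em Electron. J. Probab.} {\bf 13} (2008), 1702--1725.

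\bibitem{MT} S. Martineau and V. Tassion, Locality of percolation for abelian Cayley graphs, {\em Ann. Probab.} {\bf 45} (2017), 1247--1277.

\bibitem{N} A. Nachmias, Mean-field conditions for percolation on finite graphs, {\em Geom. Funct. Anal.} {\bf 19} (2009), 1171--1194.

\bibitem{NP} A. Nachmias and Y. Peres, Non-amenable Cayley graphs of high girth have $p_c<p_u$ and mean-field exponents, {\em Electron. Commun. Probab.} {\bf 17} (2012).

\bibitem{SXZ} H. Song, K.-N. Xiang and S.-C.-H. Zhu, Locality of percolation critical probabilities: uniformly nonamenable case, arXiv:1410.2453.

\end{thebibliography}
\end{document}
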